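\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{mt}{Main Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{obs}{Observation}

\begin{document}

\title[Divergent Fourier series in bounded systems]{Divergent Fourier series in bounded orthonormal systems.\\ The sharp form of a theorem of Bochkarev}
\author{Claude}
\date{Autonomous unpublished manuscript}

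\begin{abstract}
We determine the Orlicz classes in which every uniformly bounded orthonormal system has a divergent Fourier series. For nondecreasing $\Psi\ge1$, the class $L\Psi(L)$ has this property if and only if $\liminf_{u\to\infty}\Psi(u)/\sqrt{\log u}=0$. The case $\Psi=1$ is Bochkarev's theorem of 1975. In particular, almost everywhere divergence below $L\sqrt{\log L}$, previously known for the Walsh and trigonometric systems in their usual order, holds for every sequence of distinct characters of a compact abelian group. The proof applies the structure theory of measure preserving systems to the shifts of the given sequence of functions.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Historical background.}
This paper is concerned with the amount of integrability that is compatible with the divergence of a Fourier series. Kolmogorov \cite{Kol} found an integrable function whose trigonometric Fourier series diverges almost everywhere. By the theorems of Carleson \cite{Car} and Hunt \cite{Hu}, no such function belongs to $L^p$ with $p>1$. Antonov \cite{An} extended convergence to $L\log L\log\log\log L$, and a recent preprint \cite{OAI} announces it for $L\log L$.

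Kolmogorov's example has been improved in several stages. After the work of Chen \cite{Ch}, K\"orner \cite{Kor} placed it in $L\Psi(L)$ for any $\Psi(u)=o(\log\log u)$. Konyagin \cite{Kon} reached $\Psi(u)=o(\sqrt{\log u/\log\log u})$. The range $\Psi(u)=o(\sqrt{\log u})$ was obtained by Bochkarev for the Walsh system (see \cite{Bo2}), and very recently by Gabdullin \cite{Ga} for the trigonometric system. These constructions use the group law of the system and explicit formulas for its Dirichlet kernels.

Alexits and Olevskii asked whether Kolmogorov's phenomenon is a consequence of orthogonality and uniform boundedness alone; see \cite{Dv} for the history. Bochkarev \cite{Bo1} proved that it is: every uniformly bounded orthonormal system admits an integrable function whose Fourier series diverges on a set of positive measure. Kazarian showed that this set need not have full measure, and found the sharp lower bound for its size (see \cite{Ka}). Versions of Bochkarev's theorem in variable exponent spaces, with an exponent adapted to the system, appear in \cite{KSZ} and \cite{Dv}.

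\subsection{Formulation of the main problem; context.}
Let $(\varphi_n)_{n\ge1}$ be a sequence of bounded functions, real or complex, on a probability space $(Y,\PP)$. For $f\in L^1$ and a finite interval $J$ of indices, put
$$S_Jf:=\sum_{j\in J}\ip{f}{\varphi_j}\varphi_j,\qquad S_nf:=S_{[1,n]}f,\qquad S^*f:=\sup_J|S_Jf|.$$
Thus $S^*f=\infty$ exactly where the partial sums are unbounded. Throughout, $\Psi:[0,\infty)\to[1,\infty)$ is nondecreasing, and $L\Psi(L)$ is the class of functions with $\int|f|\Psi(|f|)<\infty$.

\begin{defn}
We call $L\Psi(L)$ a \emph{universal divergence class} if, for every uniformly bounded orthonormal system, it contains a function whose Fourier series diverges on a set of positive measure.
\end{defn}

The quantitative form of the question of Alexits and Olevskii is the following.

\medskip
\noindent\textbf{Main Problem.} \textit{Describe the universal divergence classes.}
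\medskip

Bochkarev's theorem says that $L^1$ is such a class. We are not aware of an earlier result showing that $L(\log L)^\alpha$ is one for any $\alpha>0$. In the other direction there is a classical obstruction. By the dual form of Khinchin's inequality, the Rademacher coefficients of a function in $L\sqrt{\log L}$ are square summable, so its Rademacher series converges almost everywhere (see \cite{Zy}). Hence
\begin{equation}\label{rad}
L\sqrt{\log L}\ \text{ is not a universal divergence class.}
\end{equation}

\subsection{Main results.}
We prove that \eqref{rad} is the only obstruction.

\begin{mt}\label{MT1}
Let $(\varphi_n)_{n\ge1}$ be an orthonormal system on a probability space, with $|\varphi_n|\le M$ for all $n$. If
\begin{equation}\label{psi}
\liminf_{u\to\infty}\frac{\Psi(u)}{\sqrt{\log u}}=0,
\end{equation}
then there is $f\in L\Psi(L)$ such that $\sup_n|S_nf|=\infty$ on a set of measure at least $M^{-2}$.
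\end{mt}

Together with \eqref{rad}, this solves the Main Problem.

\begin{cor}[\textsf{Characterization}]
The class $L\Psi(L)$ is a universal divergence class if and only if \eqref{psi} holds. In particular, for $\alpha\ge0$, the class $L(\log L)^\alpha$ is one if and only if $\alpha<\frac12$.
\end{cor}

The case $M=1$ gives the next statement.

\begin{cor}[\textsf{Characters in any order}]
Assume \eqref{psi}. For every sequence of distinct characters of a compact abelian group, some $f\in L\Psi(L)$ has almost everywhere unbounded partial sums. This applies to every rearrangement of the system $(\exp(2\pi i n t))_{n\in\Z}$, of the Walsh system, and of any Vilenkin system.
\end{cor}

Main Theorem \ref{MT1} follows from a finite statement, for which orthogonality is more than we need. We call $(\varphi_n)$ a \emph{bounded Bessel sequence} if $|\varphi_n|\le1$ and $\|\sum a_n\varphi_n\|_2^2\le\sum|a_n|^2$ for all finite sums. For such a sequence each $S_J$ is a positive semidefinite contraction of $L^2$.

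\begin{mt}\label{MT2}
Let $(\varphi_n)_{n\ge1}$ be a bounded Bessel sequence with
\begin{equation}\label{mass}
\limsup_{N\to\infty}\frac1N\sum_{n\le N}\|\varphi_n\|_2^2>0.
\end{equation}
There is a constant $C$, depending on the sequence, such that for every integer $m\ge C$ some function $f$ satisfies
\begin{equation}\label{ex}
\|f\|_1<C,\qquad \|f\|_\infty\le\exp(Cm^2),\qquad \PP\big(S^*f>m/C\big)>1/C.
\end{equation}
\end{mt}

\subsection{The fundamental idea.}
A general system has no group law, but it can be shifted: $(\varphi_j)_j\mapsto(\varphi_{n+j})_j$. We pass to limits in distribution of these shifts and obtain a measure preserving system. There are then three possibilities.

\begin{itemize}
\item Some long blocks have small \emph{energy}; for characters, this is the normalized additive energy of the frequencies. Such blocks behave like Rademacher functions, and a Gaussian tail gives \eqref{ex}.
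\item Long blocks have large energy, and the system is relatively weakly mixing. Then a product of $m$ conditionally independent factors gives \eqref{ex}.
\item The system has a component of finite rank and large energy. Suitable shifts act on this component as independent elements of a compact group, which takes over the role of the missing group law.
\end{itemize}

In the last case we find $m$ disjoint \emph{shells} in a single Dirichlet kernel, whose contributions add up to a quantity of order $m$. They play the part of the dyadic annuli around the singularity of the classical kernel. By conditioning the group elements, we change the kernel on all the shells at once, at the price of a density bounded by $\exp(Cm^2)$.

\subsection{Remarks.}
1) Prescribing independent fast oscillations on the support of $f$, so that many pieces of a kernel contribute with the same sign, goes back to Kolmogorov. A time-frequency version of this alignment is in Lie \cite[Section 8]{Lie}. The balance between $m$ scales and $m^2$ binary digits is that of \cite{Bo2} and \cite{Ga}. Sections \ref{s:mult} and \ref{s:MT2} are closest to \cite{Ga}, where $O(m)$ labels per scale are compared by means of geometric progressions of phases. Testing equality by random labels is standard in complexity theory; see for instance \cite{AW}.

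2) The alternative between finite rank and relative weak mixing is due to Furstenberg \cite{Fu} and Zimmer \cite{Zi}. Enlarging a system in order to simplify its factors is an idea used by Austin \cite{Au}. Lemma \ref{indep} is a form of the subsequence principle of Aldous \cite{Al}. Lemma \ref{lind} adapts the detecting matrices of Lindstr\"om \cite{Li}; the fact that powers of two are subset sums of few numbers was studied by Moulton \cite{Mo} and Develin \cite{De}. We prove the forms of these statements that we need.

\begin{obs}
The paper is organized as follows.
\begin{itemize}
\item Section \ref{s:model} builds the measure preserving system.
\item Section \ref{s:two} treats the first two possibilities above.
\item Section \ref{s:groups} constructs the compact groups, Section \ref{s:shells} the shells, and Section \ref{s:mult} the input functions for the third.
\item Sections \ref{s:MT2} and \ref{s:MT1} complete the proofs of Main Theorems \ref{MT2} and \ref{MT1}.
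\item Section \ref{s:final} contains final remarks.
\end{itemize}
The letters $c,C$ denote positive constants that may depend on the sequence $(\varphi_n)$, but never on $m$. For a matrix, $\|\cdot\|$ is the Hilbert--Schmidt norm.
\end{obs}

\section{Main definitions and preliminaries}\label{s:model}

Until the end of Section \ref{s:MT2} we fix a sequence as in Main Theorem \ref{MT2}, and set $\varphi_n=0$ for $n\le0$.

\subsection{Limits of shifts.}
Let $\Omega=\{w\in\C:|w|\le1\}^{\Z}$, with the shift $(\sigma\omega)_j=\omega_{j+1}$. Let $\mu^{(n)}$ be the law of $(\varphi_{n+j})_{j\in\Z}$, and let $\K$ be the weak closure of $\{\mu^{(n)}:n\in\Z\}$. This is a compact metrizable space, invariant under $\sigma_*$. Under each $\mu\in\K$ the coordinates $\omega_j$ form a bounded Bessel sequence. On $(\Omega,\mu)$, the symbol $S_J$ refers to this sequence.

\begin{defn}[\textsf{configuration}]
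A \emph{configuration} over $\mu\in\K$ is a finite family $(\omega^i)_{i\in I}$ of $\Omega$-valued random variables, on any probability space, whose joint law is a weak limit of laws of families $(\sigma^{n_i}\omega)_{i\in I}$ with $\omega\sim\mu$. For a function $f$ on that space we put
$$S^i_Jf=\sum_{j\in J}\ip f{\omega^i_j}\omega^i_j,\qquad S^*f=\sup_{i,J}|S^i_Jf|.$$
\end{defn}

In particular, $(\Omega,\mu)$ itself carries a configuration with one element.

\begin{lem}[\textsf{transference}]\label{transfer}
If \eqref{ex} holds for a function on some configuration, then it holds, with the same $m$ and $C$, for a function on $(Y,\PP)$.
\end{lem}

\begin{proof}
Finitely many pairs $(i,J)$ suffice in the last inequality of \eqref{ex}. Replace $f$ by its conditional expectation given $(\omega^i)_{i\in I}$. Then replace it by a continuous function on $\Omega^I$ that is close in $L^1$ and has the same uniform bound. The strict inequalities persist.

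The law of the configuration is also a limit of laws of families $(\sigma^{n_i}\omega)_i$ with $\omega\sim\mu^{(0)}$. Along this limit, $\|f\|_1$ and the finitely many relevant coefficients converge, so the functions $S^i_Jf$ converge uniformly on $\Omega^I$. By the portmanteau theorem, \eqref{ex} holds for one of the approximating families. For that family $S_J^i$ is the operator $S_{n_i+J}$ of the original sequence.
\end{proof}

\subsection{A measure preserving system.}
Let $Z=\K\times\Omega^{\N}$. For a point $z=(\mu,\eta_1,\eta_2,\dots)$ of $Z$ write
$$\mu_z=\mu,\qquad Tz=(\sigma_*\mu,\sigma\eta_1,\sigma\eta_2,\dots).$$
Let $\zeta$ be a $T$-invariant probability measure. Then $\mu_z(d\omega)\zeta(dz)$ is invariant under $T\times\sigma$ on $W=Z\times\Omega$. Likewise, $\mu_z(d\omega)\mu_z(d\omega')\zeta(dz)$ is invariant under $T\times\sigma\times\sigma$ on $W_2=Z\times\Omega\times\Omega$.

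Let $\X$ be the compact space of probability measures on $W$. Define $x(z,\omega)\in\X$ as the limit of the empirical measures of the forward orbit of $(z,\omega)$, with a fixed value where there is no limit. This map is Borel and invariant. By the ergodic theorem it generates the invariant $\sigma$-algebra of $W$ modulo null sets, whatever $\zeta$ is.

\begin{lem}\label{base}
There is an ergodic $\zeta$ such that $\iint|\omega_0|^2d\mu_z\,d\zeta>0$ and every invariant function on $W_2$ is almost everywhere a function of $x=x(z,\omega)$ and $x'=x(z,\omega')$.
\end{lem}

\begin{proof}
By \eqref{mass}, some limit point $\zeta_0$ of $N^{-1}\sum_{n\le N}\delta_{\mu^{(n)}}$ is an invariant measure on $\K$ that gives $|\omega_0|^2$ a positive mean. We first work with the invariant measure $\zeta'$ on $Z$ under which $\mu\sim\zeta_0$ and, given $\mu$, the $\eta_i$ are independent with law $\mu$.

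Let $F\in C(W)$ satisfy $|F|\le1$ and depend only on $\mu,\eta_1,\dots,\eta_k,\omega$. The limit
$$h(\omega,\omega')=\lim_{N\to\infty}\frac1N\sum_{n<N}F(T^nz,\sigma^n\omega)\overline{F(T^nz,\sigma^n\omega')}$$
exists almost everywhere. For almost every $(\mu,\eta_1,\dots,\eta_k)$ it is the kernel of a self-adjoint Hilbert--Schmidt contraction of $L^2(\mu)$, also denoted by $h$.

For distinct $i,j>k$, each of $h(\omega,\eta_i)$, $h(\eta_i,\eta_j)$, $h(\eta_j,\omega')$ is the integral of a continuous function on $W$ against $x$ or $x'$. For $p\ge2$, the law of large numbers expresses the kernel of the operator $h^p$ as a limit of averages of products
$$h(\omega,\eta_{i_1})h(\eta_{i_1},\eta_{i_2})\cdots h(\eta_{i_{p-1}},\omega')$$
over disjoint sets of indices larger than $k$. So this kernel is a function of $(x,x')$. Since $h-h(1-h^2)^N\to h$ in Hilbert--Schmidt norm, $h$ itself agrees almost everywhere with a Borel function of $(x,x')$.

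This almost everywhere identity passes to almost every ergodic component $\zeta$ of $\zeta'$, simultaneously for a countable set of $F$ that is dense in the unit ball of $C(W)$. Choose such a component that gives $|\omega_0|^2$ a positive mean. By polarization, the functions $F(z,\omega)\overline{F(z,\omega')}$ span a dense subspace of $L^2(W_2)$. The mean ergodic theorem finishes the proof.
\end{proof}

We fix this $\zeta$. By ergodicity, $x$ is independent of $z$; let $\rho$ be its law. We write $\E_z$ for expectation under $\mu_z$, and regard $\E_z[F\mid x]$ as a function on $(\X,\rho)$. Since $x$ is invariant,
\begin{equation}\label{cov}
\E_z[F\circ\sigma^n\mid x]=\E_{T^nz}[F\mid x].
\end{equation}

\begin{defn}[\textsf{return sequence}]
Let $D$ be a measurable map from $Z$ to a separable metric space, which we call the \emph{data}. A sequence $n_t\to\infty$ is a \emph{return sequence} for $z$ if
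$$D(T^{n_t+j}z)\to D(T^jz)\qquad\text{for every }j\in\Z.$$
The data will always include the maps $z\mapsto\E_z[F\mid x]\in L^2(\rho)$, for $F$ in a countable dense subset of $C(\Omega)$.
\end{defn}

For almost every $z$, any finitely many conditions $\operatorname{dist}(D(T^{n+j}z),D(T^jz))<\epsilon$ hold together for a set of $n$ of positive lower density. This follows from Birkhoff's theorem, applied to a countable base of open sets. In particular, return sequences exist for almost every $z$.

\begin{lem}[\textsf{independent copies}]\label{indep}
For almost every $z$ and every $m$, a family of $m$ copies of $\omega\sim\mu_z$ that share the value of $x$, and are conditionally independent given $x$, is a configuration over $\mu_z$.
\end{lem}

\begin{proof}
For $F\in C(\Omega)$ let $F^\circ(z,\omega)=F(\omega)-\E_z[F\mid x]$. The function $F^\circ(z,\omega)\overline{F^\circ(z,\omega')}$ is orthogonal to all functions of $(x,x')$. By Lemma \ref{base} its ergodic averages tend to zero. Hence, for $F'\in C(\Omega)$,
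$$\int\frac1N\sum_{n<N}\Big|\int F^\circ(T^nz,\sigma^n\omega)F'(\omega)\,d\mu_z\Big|^2d\zeta\longrightarrow0.$$
Along a subsequence of $N$, the integrand tends to zero for almost every $z$ and all $F,F'$ in a countable dense set. Approximate returns have positive lower density, so there is a return sequence along which all the inner integrals tend to zero. Along it,
$$F\circ\sigma^{n_t}\to\E_z[F\mid x]\quad\text{weakly in }L^2(\mu_z),\qquad F\in C(\Omega).$$
Letting $t_m\to\infty$, then $t_{m-1}\to\infty$, and so on, we obtain
$$\E_z\prod_iF_i\circ\sigma^{n_{t_i}}\longrightarrow\E_z\prod_i\E_z[F_i\mid x].\qedhere$$
\end{proof}

\subsection{Components of finite rank.}

\begin{defn}[\textsf{frame}]
A \emph{frame} of rank $r$ consists of a set $\X_0\subset\X$ with $\rho(\X_0)>0$, a measurable column vector $\e:W\to\C^r$, and a measurable map $U:Z\times\X\to\mathrm U(r)$, such that for almost every $x\in\X_0$:
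\begin{itemize}
\item $\E_z[\e\e^*\mid x]=I$ and $\e(Tz,\sigma\omega)=U(z,x)\e(z,\omega)$ almost everywhere;
\item $z\mapsto\E_z[\omega_0\e^*\mid x]$ is not zero in $L^2(\zeta)$.
\end{itemize}
For $x\notin\X_0$ we set $\e=0$ and $U=I$.
\end{defn}

The function $|\e|^2$ is invariant, so it equals $r$ when $x\in\X_0$. Let $U_n$ be the cocycle generated by $U$, and introduce the row vectors $c_j(z,x)=\E_z[\omega_j\e^*\mid x]$. Then $|c_j|\le1$, and
\begin{equation}\label{coc}
U_{j+n}(z,x)=U_j(T^nz,x)U_n(z,x),\qquad c_{j+n}(z,x)=c_j(T^nz,x)U_n(z,x).
\end{equation}
The operator $Pf=\E_z[f\e^*\mid x]\e$ is an orthogonal projection in $L^2(\mu_z)$. It has norm at most $r$ on every $L^p(\mu_z)$, and $P\omega_j=c_j\e$. In particular, the vectors $c_j(z,\cdot)$ satisfy Bessel's inequality in $L^2(\rho)$.

Put
$$\kappa_\ell(\omega,\omega')=\frac1\ell\sum_{0\le j<\ell}\omega_j\overline{\omega'_j},\qquad
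s_\ell(z,x)=\frac1\ell\Big\|\big(\E_z[\omega_i\overline{\omega_j}\mid x]\big)_{0\le i,j<\ell}\Big\|.$$
By Cauchy--Schwarz,
\begin{equation}\label{sl}
\E_z\big[|\kappa_\ell(\cdot,\eta)|^2\mid x\big]\le s_\ell(z,x)\qquad\text{for every }\eta\in\Omega.
\end{equation}

\begin{lem}\label{FZ}
If there is no frame, then $s_\ell\to0$ in $L^2(\zeta\otimes\rho)$.
\end{lem}

\begin{proof}
Take $\omega,\omega'$ conditionally independent given $(z,x)$. This defines a measure preserving system on which the $\kappa_\ell$ are ergodic averages, and $\|\kappa_\ell\|_2=\|s_\ell\|_2$. Suppose that their limit $\kappa_\infty$ is not zero.

On the fibre over $(z,x)$, the function $\kappa_\infty$ is a positive semidefinite Hilbert--Schmidt kernel. Its eigenvalues are invariant, hence depend only on $x$. On a set $\X_0$ of positive measure, the largest eigenvalue is positive and has a fixed multiplicity $r$. Let $\e$ be a measurable orthonormal basis of its eigenspace. The invariance of $\kappa_\infty$ provides $U$. If $c_0$ vanished identically, so would all the $c_j$. Then every $\kappa_\ell$, and hence $\kappa_\infty$, would annihilate $\e$, which is absurd. After shrinking $\X_0$ we have a frame.
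\end{proof}

\begin{lem}\label{schur}
Suppose that the frame has the least possible rank. Let $H(z,x)$ be a measurable Hermitian matrix on $Z\times\X_0$ with $H(Tz,x)=U(z,x)H(z,x)U(z,x)^*$. Then $H$ is almost everywhere a scalar matrix that depends only on $x$.
\end{lem}

\begin{proof}
By ergodicity, the eigenvalues of $H$ depend only on $x$. If $H$ is not scalar, its top eigenspace has a fixed dimension $r'<r$ for a set of $x$ of positive measure. On that set choose a measurable unitary $O(z,x)$ whose first $r'$ columns span this eigenspace. The matrix $O(Tz,x)^*U(z,x)O(z,x)$ is block diagonal. One of the two corresponding parts of $O^*\e$ is correlated with $\omega_0$, and gives a frame of smaller rank.
\end{proof}

\section{Two cases that need no group}\label{s:two}

Let $P$ be either the projection of a frame or the identity $I$; in the second case put $r=1$. Set $\psi_j=P\omega_j$, and define the \emph{energy} by
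$$\En^P_\ell(z)=\ell\iint|\kappa^P_\ell|^4\,d\mu_z\,d\mu_z,\qquad
\kappa_\ell^P(\omega,\omega')=\frac1\ell\sum_{0\le j<\ell}\psi_j(\omega)\overline{\psi_j(\omega')}.$$
In this section $S=S_{[0,\ell)}$, and $\E$ without a subscript refers to auxiliary random choices.

\subsection{Small energy.}

\begin{prop}\label{gauss}
If $\liminf_\ell\int\En^P_\ell\,d\zeta=0$, then the conclusion of Main Theorem \ref{MT2} holds.
\end{prop}

\begin{proof}
Let $q(\omega)=\kappa^P_\ell(\omega,\omega)\le r$. The quantity $\E_zq$ is at most $1$, and its $\zeta$-mean is positive and independent of $\ell$. So there is $\delta_0>0$ for which we can choose $\ell$ and $z$ with $\E_zq\ge2\delta_0$ and with $\En^P_\ell(z)$ as small as we wish in terms of $m$. Put $E=\{q\ge\delta_0\}$; then $\int_Eq\ge\delta_0$.

Let $\gamma_j$ be independent standard complex Gaussians and $\Gamma=\ell^{-1/2}\sum_{j<\ell}\gamma_j\psi_j$. For $w\in\C$ put
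$$F(w)=\exp(m^2)\frac w{|w|}\one_{|w|>m}.$$
If $w$ is a standard complex Gaussian, then $\E|F(w)|=1$ and $\tau:=\E F(w)\bar w\ge m$. The function $F_1(w)=F(w)-\tau w$ is odd and orthogonal to $w$ and $\bar w$, so its Hermite expansion starts in degree at least three. It also commutes with rotations. By Mehler's formula,
$$\big|\E F_1(w)\overline{F_1(w')}\big|\le\exp(m^2)\,|\E w\overline{w'}|^3$$
for complex linear combinations $w,w'$ of the $\gamma_j$ of variance one. Define
$$f=\one_E\sqrt q\,F(\Gamma/\sqrt q)=\tau\one_E\Gamma+f_1.$$
Then $\E\|f\|_1\le1$ and $\|f\|_\infty\le\sqrt r\exp(m^2)$. Moreover,
\begin{equation}\label{err}
\E\|SPf_1\|_2^2\le\E\sum_{j<\ell}|\ip{f_1}{\psi_j}|^2
\le\ell\iint|\kappa_\ell^P|\,\big|\E f_1(\omega)\overline{f_1(\omega')}\big|
\le\delta_0^{-2}\exp(m^2)\,\En^P_\ell(z).
\end{equation}

For the main term put $h=P(\one_E\Gamma)$. We have $\E\|Sh\|_2^2\le1$ and $\E\|h\|_4^4\le C$, while
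$$\E\ip{Sh}h=\sum_{j<\ell}\E|\ip{\one_E\Gamma}{\psi_j}|^2\ge\frac1\ell\sum_{j<\ell}\Big(\int_E|\psi_j|^2\Big)^2\ge\delta_0^2.$$
The set where $|Sh|\le\delta_0^2/2$ contributes at most $\delta_0^2/2$ to the left side. By H\"older's inequality, $|Sh|>\delta_0^2/2$ with probability at least $c$ in $(\gamma,\omega)$.

If the energy is small enough, \eqref{err} now shows that $|SPf|>\delta_0^2m/4$ with probability at least $c/2$. The choices of $\gamma$ with $\|f\|_1>4/c$ have probability at most $c/4$. Hence some $\gamma$ gives both $\|f\|_1\le4/c$ and $\mu_z(|SPf|>\delta_0^2m/4)\ge c/4$. Apply Lemma \ref{transfer} to $Pf$.
\end{proof}

\subsection{Large energy and no frame.}

\begin{prop}\label{diffuse}
If there is no frame and $\liminf_\ell\int\En^I_\ell\,d\zeta>0$, then the conclusion of Main Theorem \ref{MT2} holds.
\end{prop}

\begin{proof}
Write $\kappa=\kappa_\ell$. We have $|\kappa|\le1$ and $\int|\kappa(\omega,\eta)|^2d\mu_z(\eta)\le1/\ell$, so $\En^I_\ell\le1$. By Lemma \ref{FZ} there is $\delta_0>0$ such that, for every $m$, we can choose a multiple $\ell=mN$ of $m$ and a point $z$ as in Lemma \ref{indep} with
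$$\En^I_\ell(z)\ge\delta_0,\qquad\int s_\ell(z,x)\,d\rho\le1/m.$$

\smallskip\noindent\textsf{Step 1. A function that is small on every fibre.}
Take independent points $\eta_1,\dots,\eta_N$ with law $\mu_z$, and independent random signs $\epsilon_i$. Put
$$g=\sum_i\epsilon_i\kappa(\cdot,\eta_i),\quad
h=\sum_i\epsilon_i|\kappa(\cdot,\eta_i)|^2\kappa(\cdot,\eta_i),\quad
q(x)=\sum_i\E_z\big[|\kappa(\cdot,\eta_i)|^2\mid x\big].$$
Then $g=\sum_{j<\ell}a_j\omega_j$ with $\E\|g\|_2^2\le\E\sum|a_j|^2\le1/m$, and $\E\ip hg\ge\delta_0/m$. Independence and \eqref{sl} give
$$\E|h(\omega)|^4\le\frac1m+\frac3{m^2}\le\frac4m,\qquad
\E\int q^2d\rho\le\frac1{m^2}+\frac1m\int s_\ell\,d\rho\le\frac2{m^2}.$$
Also $\E_z[|h|\mid x]\le q$, and the average of $\E_z[|h|^2\mid x]$ over the signs is at most $q$. Therefore the truncation $h'=h\one_{|h|\le K}\one_{q\le K/m}$, with $K\ge1$, satisfies
$$\E\|h-h'\|_2^2\le\frac4{mK^2}+\frac2{mK}\le\frac6{mK}.$$
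For $K=24/\delta_0^2$ we obtain
$$\frac{\delta_0}{2m}\le|\E\ip{h'}g|\le m^{-1/2}\big(\E\ip{Sh'}{h'}\big)^{1/2}.$$
Fix a realization with $\ip{Sh'}{h'}\ge\delta_0^2/(4m)$, and split $h'/K$ into its four nonnegative parts. One of them, say $u$, satisfies
$$0\le u\le1,\qquad\E_z[u\mid x]\le1/m,\qquad\ip{Su}u\ge\delta_1/m,$$
where $\delta_1>0$ depends only on $\delta_0$.

\smallskip\noindent\textsf{Step 2. A product of $m$ copies.}
Let $w=1+m(u-\E_z[u\mid x])$. Then $0\le w\le m+1$, $\E_z[w\mid x]=1$ and $\|w\|_2^2\le2m$. For large $m$,
$$|\ip{Sw}u|\ge\delta_1-\|u\|_2\ge\delta_1/2.$$
Let $A=\{|Sw|>\delta_1m/4\}$. Its complement contributes at most $\delta_1/4$ to this inner product, so Cauchy--Schwarz gives $\int_Au\ge\delta_1^2/(32m)$. Since $\E_z[u\one_A\mid x]\le1/m$, it follows that
$$\mu_z(A\mid x)\ge\E_z[u\one_A\mid x]\ge c/m$$
on a set of $x$ of measure at least $c$.

On the configuration of Lemma \ref{indep} take $f=\prod_{i\le m}w(\omega^i)$. Then $\|f\|_1=1$, $\|f\|_\infty\le(m+1)^m$ and $S^i_{[0,\ell)}f=(Sw)(\omega^i)$. Some $\omega^i$ lies in $A$ with probability at least $c(1-\exp(-c))$. Apply Lemma \ref{transfer}.
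\end{proof}

\section{The compact groups}\label{s:groups}

By Propositions \ref{gauss} and \ref{diffuse}, we may assume from now on that there is a frame. We fix one of least rank $r$, and we may also assume that
\begin{equation}\label{energy}
\liminf_\ell\int\En_\ell^P\,d\zeta>0.
\end{equation}

\subsection{Where long kernels concentrate.}
Define the $r\times r$ matrices and the measures
$$\kk_\ell(z,x,y)=\frac1\ell\sum_{0\le j<\ell}c_j(z,y)^*c_j(z,x),\qquad
d\lambda_\ell=\ell\Big(\int\|\kk_\ell\|^2d\zeta\Big)d\rho(x)\,d\rho(y).$$

\begin{lem}\label{coupling}
There are finite measures $0\ne\lambda_*\le\lambda$ on $\X_0\times\X_0$, with marginals at most $\rho$, that have the following properties.
\begin{itemize}
\item[(i)] Along one subsequence of $\ell$, we have $\lambda_\ell(A\times A')\to\lambda(A\times A')$ for all measurable $A,A'$.
\item[(ii)] There is a measurable unitary matrix $V(z,x,y)$ such that
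$$U(z,y)=V(Tz,x,y)\,U(z,x)\,V(z,x,y)^*\qquad(\zeta\otimes\lambda_*)\text{-almost everywhere}.$$
\end{itemize}
\end{lem}

\begin{proof}
We have $\|\kk_\ell\|\le1$. By Bessel's inequality, the $\rho$-integral of $\ell\|\kk_\ell\|^2$ in either $x$ or $y$ is at most $1$. Since $\kappa^P_\ell(\omega,\omega')=\e(\omega')^*\kk_\ell\,\e(\omega)$, assumption \eqref{energy} gives
\begin{equation}\label{third}
L\iiint\|\kk_L\|^3\,d\zeta\,d\rho\,d\rho\ge c\qquad\text{for large }L.
\end{equation}
By \eqref{coc}, $\kk_\ell=\ell^{-1}\sum_{j<\ell}\mathcal U^j\kk_1$, where
$$(\mathcal UF)(z,x,y)=U(z,y)^*F(Tz,x,y)U(z,x).$$
Consequently
\begin{equation}\label{sub}
\|\kk_L(z,x,y)\|\le\frac1L\sum_{n<L}\|\kk_\ell(T^nz,x,y)\|+\frac{2\ell}L.
\end{equation}

Let $\tilde\lambda_L$ be the average over $0\le n<L$ of the images of $L\|\kk_L\|^2d\zeta\,d\rho\,d\rho$ under $z\mapsto T^nz$. Its $(x,y)$-marginal is $\lambda_L$. Its $(z,x)$- and $(z,y)$-marginals are at most $\zeta\otimes\rho$. Let $\tilde\lambda$ be a weak limit along a subsequence, and let $\lambda$ be its $(x,y)$-marginal. By Lusin's theorem and the bounds on the marginals, the convergence extends to continuous functions of finitely many bounded measurable functions of $(z,x)$ or of $(z,y)$. This gives (i), and shows that $\lambda$ is carried by $\X_0\times\X_0$.

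For every Borel set $E\subset\X\times\X$, the measure $\tilde\lambda(\cdot\times E)$ is $T$-invariant and at most $\zeta$. By ergodicity it is a multiple of $\zeta$. Thus $\tilde\lambda=\zeta\otimes\lambda$. Now \eqref{third} and \eqref{sub} give $\iint\|\kk_\ell\|\,d\zeta\,d\lambda\ge c$ for every $\ell$. By the mean ergodic theorem, $\kk_\ell$ converges in $L^2(\zeta\otimes\lambda)$ to a limit $\kk\ne0$ with $\mathcal U\kk=\kk$.

The matrix $H=\kk^*\kk$ satisfies $H(Tz,x,y)=U(z,x)H(z,x,y)U(z,x)^*$. Write $\lambda(dx,dy)=\lambda^x(dy)\rho(dx)$. Apply Lemma \ref{schur} to $\int_AH(z,x,y)\lambda^x(dy)$, for $A$ in a countable algebra generating the Borel sets. It follows that $H$ is scalar almost everywhere. By ergodicity it does not depend on $z$. Let $\lambda_*$ be the restriction of $\lambda$ to $\{H\ne0\}$, and put $V=\kk H^{-1/2}$.
\end{proof}

From now on the data $D$ also include the maps that send $z$ to $c_0(z,\cdot)$ and $U(z,\cdot)$ in $L^2(\rho)$, and to $V(z,\cdot,\cdot)$ in $L^2(\lambda_*)$. Along a return sequence we then have, for every $j$,
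\begin{equation}\label{ret}
U_j(T^{n_t}z,\cdot)\to U_j(z,\cdot),\qquad c_j(T^{n_t}z,\cdot)\to c_j(z,\cdot)\qquad\text{in }L^2(\rho).
\end{equation}

\subsection{Returns distributed by Haar measure.}
We use two classical facts. A nonempty compact Hausdorff semigroup with separately continuous multiplication contains an idempotent \cite{El}. A probability measure $\nu$ on a compact metrizable group with $\nu*\nu=\nu$ is the Haar measure of a closed subgroup \cite{KI}.

\begin{lem}\label{haar}
For almost every $z$ there are a return sequence $(n_t)$ and closed subgroups $G_x\subset\mathrm U(r)$, whose Haar measures $\nu_x$ depend measurably on $x$, such that the law of $(x,U_{n_t}(z,x))$ converges to $\nu_x(dg)\rho(dx)$. Moreover, $\int g\,d\nu_x(g)=0$ for almost every $x\in\X_0$.
\end{lem}

Since the law of $x$ is fixed, this convergence holds against all bounded test functions that are measurable in $x$ and continuous in $g$.

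\begin{proof}
Let $\mathcal Y$ be the set of all limits $\nu_x(dg)\rho(dx)$ of these laws along return sequences for $z$. It is nonempty and, by a diagonal argument, compact. Convolution in $g$, for each fixed $x$, is a separately continuous operation on measures with first marginal $\rho$.

Suppose that $(n_s)$ gives $\nu$ and $(n'_t)$ gives $\nu'$. Consider $n_s+n'_t$, and let first $t\to\infty$ and then $s\to\infty$. The data return, and by \eqref{coc} and \eqref{ret} the laws converge to $\nu*\nu'$. A diagonal sequence shows that $\nu*\nu'\in\mathcal Y$. So $\mathcal Y$ is a semigroup. It contains an idempotent $\nu$, and almost every $\nu_x$ is then a Haar measure.

Let $\bar g(x)=\int g\,d\nu_x$. By Bessel's inequality, $c_{j+n_t}(z,\cdot)$ tends weakly to zero. By \eqref{coc} and \eqref{ret} it also tends weakly to $c_j(z,\cdot)\bar g$. Hence the range of $\bar g(x)$ lies in $\bigcap_{j\in\Z}\ker c_j(z,x)$. The orthogonal projection onto this subspace satisfies the hypothesis of Lemma \ref{schur}. For $x\in\X_0$ it is not the identity, because $c_0(\cdot,x)\ne0$. It is therefore zero.
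\end{proof}

The group $\mathrm U(r)$ can be covered by at most $(C/\delta)^{2r^2}$ sets of diameter at most $\delta$. By translation invariance,
\begin{equation}\label{ball}
\nu_x(\|g-I\|\le\delta)\ge(\delta/C)^{2r^2},\qquad0<\delta\le1,
\end{equation}
where $C$ depends only on $r$.

\subsection{Partitions.}
For a partition of $\X_0$, we write $x\sim y$ if $x$ and $y$ lie in the same atom. The next lemma gives partitions that separate typical pairs of points, but rarely separate the pairs charged by $\lambda_*$.

\begin{lem}\label{part}
For every $\epsilon>0$ there is a finite measurable partition of $\X_0$ with $(\rho\otimes\rho)(x\sim y)<\epsilon$ and $\lambda_*(x\not\sim y)<\epsilon$.
\end{lem}

\begin{proof}
Take $z$ as in Lemma \ref{haar}, such that the identity in Lemma \ref{coupling}(ii) holds $\lambda_*$-almost everywhere at each point of its orbit. Put $b_t(x)=\|U_{n_t}(z,x)-I\|$. Iterating that identity gives
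$$|b_t(x)-b_t(y)|\le\|V(T^{n_t}z,x,y)-V(z,x,y)\|\to0\qquad\text{in }L^2(\lambda_*).$$
Choose $u\in(\frac12,1)$ that is not an atom of the limiting law of $b_t$, and let $A_t=\{x\in\X_0:b_t(x)<u\}$. Since the marginals of $\lambda_*$ are at most $\rho$, the $\lambda_*$-measure of the pairs separated by $A_t$ tends to zero.

On $\X_0$, the functions $\one_{A_t}$ converge weakly to $p(x)=\nu_x(\|g-I\|<u)$. By \eqref{ball}, $p\ge c$. Since $\|g-I\|^2$ is at most $4r$ and has mean $2r$, we also have $p\le\frac23$. Hence, for any finite partition, refining by $A_t$ with $t$ large multiplies $\sum_A\rho(A)^2$ by at most $1-c'$, where $c'>0$ depends only on $r$. A finite number of such refinements, each with $t$ large enough, proves the lemma.
\end{proof}

\section{Construction of the shells}\label{s:shells}

Let $\M(x,y)$ be a finite sum of products $p(x)q(y)$ of bounded functions. For an integral operator $S$ on $L^2(\mu_z)$, let $\M\circ S$ be the operator obtained by multiplying the kernel of $S$ by $\M(x(z,\omega),x(z,\omega'))$. Let $|||\M|||$ be the norm of the map $S\mapsto\M\circ S$ with respect to the operator norm. This norm is submultiplicative.

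We identify subsets of $\X\times\X$ with their indicators. If the sets $A_i$ are disjoint and the sets $A_i'$ are disjoint, then orthogonality gives
\begin{equation}\label{block}
\Big|\Big|\Big|\bigcup_iA_i\times A_i'\Big|\Big|\Big|\le1.
\end{equation}

For $v:\X\to\C^r$ write $[v]=v(x)^*\e$. Then $\|[v]\|_2\le\|v\|_{L^2(\rho)}$, and
\begin{equation}\label{form}
\ip{(\M\circ S_J)[v]}{[w]}=\sum_{j\in J}\iint\M(x,y)\,\overline{c_j(z,y)v(y)}\;c_j(z,x)w(x)\,d\rho(x)\,d\rho(y).
\end{equation}
Let $N_z(\M,J)$ be the supremum of the modulus of \eqref{form} over $|v|,|w|\le1$. By \eqref{form} and \eqref{coc},
\begin{equation}\label{Nz}
N_z(\M,J)\le|J|\iint|\M|\,d\rho\,d\rho,\qquad N_z(\M,J+n)=N_{T^nz}(\M,J).
\end{equation}

\subsection{A kernel with many scales.}

\begin{lem}\label{scales}
There is $\delta_2>0$ such that the following holds for almost every $z$ and every $m$. There are an interval $J$ and successively finer finite partitions $\A_0,\dots,\A_m$ of $\X_0$, with equivalence relations $\Pi_0\supset\dots\supset\Pi_m$, such that
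$$\sum_{k=1}^mN_z(\Pi_{k-1}-\Pi_k,J)\ge\delta_2m.$$
\end{lem}

\begin{proof}
Let $\Pi$ be the equivalence relation of a finite partition. Take independent random signs $\epsilon_j$ and put $v=\ell^{-1/2}\sum_{j<\ell}\epsilon_jc_j(z,\cdot)^*$. By \eqref{form},
$$\E\ip{(\Pi\circ S_{[0,\ell)})[v]}{[v]}=\ell\iint_\Pi\|\kk_\ell\|^2\,d\rho\,d\rho.$$
Here $\Pi\circ S_{[0,\ell)}$ is a contraction, $\E|v(x)|^2\le1$ and $\E|v(x)|^4\le3$. So replacing $v$ by $v\one_{|v|\le K}$ changes the left side by at most $4/K$. Integrating in $z$, we get
$$\lambda_\ell(\Pi)\le K^2\int N_z(\Pi,[0,\ell))\,d\zeta+4/K.$$
By Lemma \ref{coupling}(i), there is therefore $\delta>0$ with the following property. If $\Pi$ carries more than half of the mass of $\lambda_*$, then
\begin{equation}\label{survive}
\int N_z(\Pi,[0,\ell))\,d\zeta\ge\delta\qquad\text{for some }\ell.
\end{equation}

Start with $\A_0=\{\X_0\}$. Given $\A_{k-1}$, choose $\ell_k$ as in \eqref{survive} for $\Pi_{k-1}$. Then refine $\A_{k-1}$ by a partition from Lemma \ref{part}, so that the result $\A_k$ satisfies
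\begin{equation}\label{kill}
(\ell_1+\dots+\ell_k)\,(\rho\otimes\rho)(\Pi_k)\le\delta/8
\end{equation}
and $\Pi_k$ still carries more than half of the mass of $\lambda_*$. Put $\Delta_k=\Pi_{k-1}-\Pi_k$. By \eqref{Nz}, \eqref{survive} and \eqref{kill}, every interval $J'$ of length $\ell_k$ has $\int N_z(\Delta_k,J')\,d\zeta\ge7\delta/8$.

Let $a_1,\dots,a_m$ be independent and uniform on $\{0,1\}$, and let $J=[0,\sum_ia_i\ell_i)$. Fix $k$ and set $n=\sum_{i>k}a_i\ell_i$. Then $J$ is the union of $[0,n+a_k\ell_k)$ and an interval of length at most $\ell_1+\dots+\ell_{k-1}$. By \eqref{kill} for $k-1$, the second interval changes $N_z(\Delta_k,\cdot)$ by at most $\delta/8$. The two possible first intervals differ by $[n,n+\ell_k)$. The triangle inequality now gives
$$\E\int N_z(\Delta_k,J)\,d\zeta\ge\frac12\cdot\frac{7\delta}8-\frac\delta8>\frac\delta4.$$
So for some $J$, the set of $z$ with $\sum_kN_z(\Delta_k,J)\ge\delta m/4$ has positive measure. Almost every orbit meets this set. By \eqref{Nz}, a translate of $J$ then works for almost every $z$.
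\end{proof}

\emph{We now fix one $z$} for which Lemmas \ref{haar} and \ref{scales} hold, and along whose orbit the almost everywhere identities above are valid. We also fix the return sequence and the groups of Lemma \ref{haar}. These choices do not depend on $m$, and constants may depend on them. We write $c_j(x)=c_j(z,x)$.

\subsection{Choosing the input vector.}

\begin{defn}[\textsf{pure section}]
Let $v:\X\to\C^r$ be measurable with $|v|\in\{0,1\}$, and let $N_0\in\N$. We call $v$ \emph{$N_0$-pure} if one of the following holds.
\begin{itemize}
\item[(F)] For almost every $x$, the orbit $G_xv(x)$ has at most $N_0$ points.
\item[(C)] For almost every $x$, the orbit $G_xv(x)$ contains $\exp(i\theta)v(x)$ for all real $\theta$.
\end{itemize}
\end{defn}

\begin{prop}\label{shells}
There are $\delta_3>0$ and $N_0$ such that for every $m$ one can find an interval $J$, an $N_0$-pure section $v$, a component $\e_a$ of $\e$, finite partitions $\A_0,\dots,\A_{m-1}$ of $\X_0$, and sets $E_k,E_k'\subset\X_0$, for which the \emph{shells}
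$$R_k=(E_k\times E'_k)\cap\Pi_{k-1},\qquad1\le k\le m,$$
are pairwise disjoint, and their union $R$ satisfies
\begin{equation}\label{R}
|\ip{(R\circ S_J)[v]}{\e_a}|\ge\delta_3m.
\end{equation}
\end{prop}

\begin{proof}
A vector annihilated by the Lie algebra of $G_x$ has a finite orbit. The orthogonal complement of the space of these vectors is spanned by eigenvectors, with nonzero eigenvalue, of the skew-Hermitian matrices in the Lie algebra. Such eigenvectors have the property in (C). So $\C^r$ has a basis of unit vectors, each of one of these two kinds.

Both kinds are described by Borel conditions on $(x,v)$. The first is $\nu_x(gv=v)>0$. The second is $\nu_x(|gv-\exp(i\theta)v|<1/n)>0$ for all $n$ and all rational $\theta$. By the Jankov--von Neumann selection theorem \cite[Theorem 18.1]{Ke}, we can choose such a basis $v_1(x),\dots,v_r(x)$ measurably. Choose $N_0$ and $\X_1\subset\X_0$, with $\rho(\X_0\setminus\X_1)\le(\delta_2/8)^2$, so that on $\X_1$ the dual basis is bounded by $N_0$ and those orbits $G_xv_i(x)$ that are finite have at most $N_0$ points.

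Take $J$, $\A_k$ and $\Delta_k=\Pi_{k-1}-\Pi_k$ from Lemma \ref{scales}. For each $k$ choose an input and an output section that attain at least half of $N_z(\Delta_k,J)$. Since $|||\Delta_k|||\le2$, restricting the inputs to $\X_1$ loses at most $\delta_2m/4$ in total. Expand the outputs in the standard basis and the inputs in the basis $v_i$. Split each $v_i\one_{\X_1}$ into two $N_0$-pure sections. By the pigeonhole principle, there are one $N_0$-pure $v$, one index $a$, and scalar functions $|p_k|,|q_k|\le1$ on $\X_0$ with
$$\sum_k|\ip{(\Delta_k\circ S_J)(q_k[v])}{p_k\e_a}|\ge cm.$$

A function with values in $[0,1]$ is an average of indicators. So, losing a factor $16$, we may assume that $p_k$ and $q_k$ are the indicators of sets $F_k$ and $F_k'$. Let $O_k$ be a random union of atoms of $\A_k$, each taken independently with probability $\frac12$. Then
$$\Delta_k(x,y)=4\,\Pi_{k-1}(x,y)\,\PP(x\in O_k,\ y\notin O_k).$$
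Losing a factor $4$, we may thus fix $O_k$ and replace the $k$-th term of the sum by $|\ip{(R_k\circ S_J)[v]}{\e_a}|$, where $E_k=F_k\cap O_k$ and $E'_k=F'_k\setminus O_k$. Since $R_k\subset\Delta_k$, the shells are disjoint.

Finally, any finite sum of complex numbers has a subsum whose modulus is at least a quarter of the sum of all the moduli. Replace $E_k$ by the empty set for the indices outside such a subsum.
\end{proof}

\section{Construction of the input functions}\label{s:mult}

\subsection{A cube of blocks.}

\begin{lem}\label{cube}
For every $Q$ there is a probability space carrying a configuration $(\omega^\Lambda)_{\Lambda\subset\{1,\dots,Q\}}$ over $\mu_z$, and random variables $x$, $\e$, $g=(g_1,\dots,g_Q)$ with $|\e|\le\sqrt r$, such that:
\begin{itemize}
\item[(a)] $x$ has law $\rho$ and, given $x$, the $g_i$ are independent with law $\nu_x$;
\item[(b)] each pair $(x,\omega^\Lambda)$ has the law of $(x,\omega)$ under $\mu_z$;
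\item[(c)] $\E[\omega_j^\Lambda\e^*\mid x,g]=c_j(x)g_\Lambda$, where $g_\Lambda=\prod_{i\in\Lambda}g_i$, in increasing order of $i$.
\end{itemize}
\end{lem}

\begin{proof}
Given $t_1,\dots,t_Q$, define on $(\Omega,\mu_z)$
$$g_i=U_{n_{t_i}}(z,x),\qquad n_\Lambda=\sum_{i\in\Lambda}n_{t_i},\qquad\omega^\Lambda=\sigma^{n_\Lambda}\omega.$$
Let $t_Q\to\infty$, then $t_{Q-1}\to\infty$, and so on. In this iterated limit, Lemma \ref{haar} shows that the law of $(x,g)$ tends to the one in (a). Removing the largest element of $\Lambda$ at each step, and using \eqref{coc} and \eqref{ret}, we also get
$$D(T^{n_\Lambda+j}z)\to D(T^jz),\qquad U_{n_\Lambda}(z,\cdot)-g_\Lambda\to0\ \text{ in }L^2(\rho).$$
Choose a sequence of tuples along which these countably many limits hold and the joint law of all the variables converges. The limit law satisfies (a). It satisfies (b) by \eqref{cov} and the choice of the data.

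Before the limit, $g$ is a function of $x$. So for continuous $F$,
$$\E_z\big[\omega^\Lambda_j\e^*F(x,g)\big]=\int c_j(T^{n_\Lambda}z,x)\,U_{n_\Lambda}(z,x)\,F(x,g)\,d\rho.$$
Passing to the limit gives (c).
\end{proof}

\subsection{Phases that test equality.}
In case (C), each conditioned group element will cost a power of $m$ in the supremum norm. To compensate, we must encode $B$ labels with only $O(B/\log B)$ elements.

\begin{lem}\label{lind}
Let $s\ge1$ and $B=s\binom{3s}s$. There are $d\le2B/s$ and vectors $\xi_b\in\{0,1\}^d$, $\theta_b\in\R^d$, $1\le b\le B$, such that $\Theta(b,b')=\exp(i\,\xi_b\cdot\theta_{b'})$ satisfies
$$\Theta(b,b)=-1,\qquad\sum_{b'}|\Theta(b,b')-1|\le6\qquad\text{for every }b.$$
\end{lem}

\begin{proof}
Index the coordinates by the sets $\tau\subset\{1,\dots,3s\}$ with $|\tau|\le s$. There are $d\le2\binom{3s}s$ of them. Index the labels by the pairs $(A,p)$, where $A\subset\{1,\dots,3s\}$, $|A|=s$ and $0\le p<s$. Choose a family $\mathcal F_{A,p}$ of $2^p$ subsets of $A$ of even cardinality, and put
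$$\xi_{A,p}(\tau)=\one\{\tau\cap A\in\mathcal F_{A,p}\},\qquad
\theta_{A',p'}(\tau)=\pi2^{-p'}(-1)^{|\tau|}\one\{\tau\subset A'\}.$$
If $A\ne A'$, adding or removing a fixed element of $A'\setminus A$ pairs off the terms of the scalar product, which is therefore zero. If $A=A'$, the scalar product equals $\pi2^{p-p'}$. This is a multiple of $2\pi$ when $p'<p$. So the sum in question is at most $2+\pi\sum_{n\ge1}2^{-n}<6$.
\end{proof}

\subsection{Multiplying the kernel.}

\begin{prop}\label{realize}
Let $v$ be $N_0$-pure and let $B=s\binom{3s}s\ge m$. There are $\vartheta\in\{0,-1\}$ and a matrix $\Theta$ indexed by $\{0,\dots,B\}^2$, with entries of modulus at most one, such that
\begin{equation}\label{Theta}
\Theta(0,\cdot)=\Theta(\cdot,0)=1,\qquad\Theta(b,b)=\vartheta,\qquad\sum_{b'}|\Theta(b,b')-1|\le6\qquad(b\ge1),
\end{equation}
and the following holds. Given measurable maps $\alpha_k,\beta_k:\X\to\{0,\dots,B\}$, put
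$$\M(x,y)=\prod_{k=1}^m\Theta(\alpha_k(x),\beta_k(y)).$$
Then some configuration carries a function $f$ with $\|f\|_1\le2\sqrt r$, $\|f\|_\infty\le\exp(CmB)$, and
\begin{equation}\label{dom}
\PP(S^*f>u)\ge\mu_z\big(|(\M\circ S_J)[v]|>u\big)\qquad\text{for all $J$ and }u>0.
\end{equation}
The constant $C$ depends only on $r$ and $N_0$.
\end{prop}

\begin{proof}
We work on the space of Lemma \ref{cube}. We shall find a density $p(x,g)\ge0$ with $\E[p\mid x]=1$ and $p\le\exp(CmB)$, a section $w$ with $|w|\le2$, and sets $\Lambda(\mathbf b)$ for $\mathbf b\in\{0,\dots,B\}^m$, such that
\begin{equation}\label{goal}
\E\big[p\,g_{\Lambda(\mathbf b)}\mid x\big]\,w(x)=\prod_k\overline{\Theta(b_k,\beta_k(x))}\;v(x).
\end{equation}
In both cases $p(x,\cdot)$ conditions each $g_i$ separately. Under this density the $g_i$ remain independent given $x$, so the mean of their ordered product is the ordered product of their means.

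\smallskip\noindent\textsf{Case (F).}
Let $\Theta(b,b')=0$ if $b=b'\ge1$, and $\Theta(b,b')=1$ otherwise. Use $Q=mB$ elements $g_{k,b}$, with $1\le k\le m$ and $1\le b\le B$. Put $\Lambda(\mathbf b)=\{(k,b_k):b_k\ne0\}$.

Condition $g_{k,b}$ to fix $v(x)$ whenever $b\ne\beta_k(x)$, and leave it free otherwise. Each condition has probability at least $1/N_0$, so $p\le N_0^{mB}$. The mean of a conditioned element fixes $v(x)$. For $x\in\X_0$ the mean of a free element is zero, by Lemma \ref{haar}. We may assume that $v=0$ outside $\X_0$, since this does not change $[v]$. Then \eqref{goal} holds with $w=v$.

\smallskip\noindent\textsf{Case (C).}
Take $\Theta$ from Lemma \ref{lind}, with $\xi_0=\theta_0=0$. Use $Q=2md$ elements $g_{k,\tau,\epsilon}$, with $k\le m$, $\tau\le d$ and $\epsilon\in\{0,1\}$. Put
$$\Lambda(\mathbf b)=\{(k,\tau,\xi_{b_k}(\tau)):k\le m,\ \tau\le d\}.$$
Each of these sets has exactly $md$ elements.

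Let $\delta=1/(2md)$, and let $A(x)$ be the mean of $g$ over the ball $\mathcal B_x=\{g\in G_x:\|g-I\|\le\delta\}$. The ball is invariant under conjugation, so $A(x)$ commutes with $G_x$. Also $\|A(x)-I\|\le\delta$. Hence $w=A^{-md}v$ satisfies $|w|\le(1-\delta)^{-md}\le2$.

For each of the finitely many angles $\theta$ that occur below, select measurably $\gamma(x,\theta)\in G_x$ with $\gamma(x,\theta)v(x)=\exp(-i\theta)v(x)$. Condition $g_{k,\tau,\epsilon}$ to lie in
$$\gamma\big(x,\epsilon\,\theta_{\beta_k(x)}(\tau)\big)\,\mathcal B_x.$$
Its mean is then $\gamma(x,\epsilon\,\theta_{\beta_k(x)}(\tau))A(x)$. Multiplying these means over $\Lambda(\mathbf b)$ and applying the product to $w$ gives $\exp(-i\sum_k\xi_{b_k}\cdot\theta_{\beta_k(x)})v(x)$. This is \eqref{goal}. Since $m\le B\le16^s$ and $d\le2B/s$, inequality \eqref{ball} gives
$$\log p\le Cmd\log(Cmd)\le C'mB.$$

\smallskip\noindent\textsf{Conclusion.}
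Put $f=p(x,g)\,w(x)^*\e$. The bounds on its norms are clear. By Lemma \ref{cube}(c) and \eqref{goal},
$$\ip f{\omega_j^{\Lambda(\mathbf b)}}=\int\prod_k\Theta(b_k,\beta_k(y))\;\overline{c_j(y)v(y)}\,d\rho(y).$$
On the set where $(\alpha_k(x))_k=\mathbf b$, the function $(\M\circ S_J)[v]$ is the linear combination of the $\omega_j$, $j\in J$, with exactly these coefficients. By Lemma \ref{cube}(b), on this set it has the same distribution as $S_J^{\Lambda(\mathbf b)}f$. Summing over $\mathbf b$ gives \eqref{dom}.
\end{proof}

\section{Proof of Main Theorem 2}\label{s:MT2}

Let $m$ be large, and take the objects given by Proposition \ref{shells}. Write $S=S_J$ and $h=[v]$, so that $\|h\|_2\le1$. Let $K\ge1$ be a constant with $3(\exp(12/K)-1)\le\delta_3/4$. Consecutive numbers of the form $s\binom{3s}s$ have bounded ratios, so we can choose $B$ of this form with $Km\le B\le Cm$. Let $\Theta$ and $\vartheta$ be as in Proposition \ref{realize}.

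By that proposition and Lemma \ref{transfer}, it remains to find $\alpha_k,\beta_k$ with
\begin{equation}\label{final}
\mu_z\big(|(\M\circ S)h|>cm\big)\ge c.
\end{equation}

\smallskip\noindent\textsf{Step 1. Random labels.}
For each $k$, give each atom of $\A_{k-1}$ a label chosen uniformly from $\{1,\dots,B\}$, all choices being independent. Let $\pi_k(x)$ be the label of the atom that contains $x$. Put
$$\alpha_k=\pi_k\one_{E_k},\qquad\beta_k=\pi_k\one_{E'_k},\qquad F=(\M\circ S)h.$$
The $k$-th factor of $\M$ equals $\vartheta$ on $R_k$, and equals $1$ outside $E_k\times E'_k$. On the remaining set $L_k=(E_k\times E'_k)\setminus R_k$, the points $x$ and $y$ lie in different atoms of $\A_{k-1}$.

Take further independent uniform labels $b_1,\dots,b_m$, and put $\chi_k(y)=\Theta(b_k,\pi_k(y))-1$ for $y\in\X_0$. Recall that the shells are disjoint. For each fixed $\omega$, the random variable $F(\omega)$ has the same law as $F'(\omega)$, where $F'=(\M'\circ S)h$ and
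$$\M'=\M_0\prod_{k=1}^m\big(1+L_k(x,y)\chi_k(y)\big),\qquad\M_0=1+(\vartheta-1)R.$$
Indeed, we have only replaced the labels of the atoms containing $x$ by independent copies.

By \eqref{block}, $|||\M_0|||\le3m$ and $|||L_k|||\le2$. The random functions $\chi_k$ are independent. By \eqref{Theta}, the mean $\bar\chi=\E\chi_k(y)$ does not depend on $k$ or $y$, and
$$|\bar\chi|\le6/B,\qquad\E|\chi_k(y)|^2\le12/B.$$

\smallskip\noindent\textsf{Step 2. The first moment.}
We have $\E\M'=\M_0\prod_k(1+\bar\chi L_k)$. Therefore
$$|||\E\M'-\M_0|||\le3m\big((1+12/B)^m-1\big)\le\delta_3m/4.$$
Since $|\vartheta-1|\ge1$, inequality \eqref{R} gives, for large $m$,
$$|\E\ip F{\e_a}|\ge\delta_3m-1-\delta_3m/4\ge\delta_3m/2.$$
As $|\e_a|\le\sqrt r$, we conclude that
\begin{equation}\label{m1}
\E\|F\|_1\ge cm.
\end{equation}

\smallskip\noindent\textsf{Step 3. The second moment.}
Write $\chi_k=\bar\chi+\chi_k^\circ$ and expand the product. This gives $F'=\sum_{I\subset\{1,\dots,m\}}F_I$, where
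$$F_I=(\M_I\circ S)\Big(h\prod_{k\in I}\chi_k^\circ\Big),\qquad
\M_I=\M_0\prod_{k\notin I}(1+\bar\chi L_k)\prod_{k\in I}L_k.$$
The multipliers $\M_I$ are not random. If $I\ne I'$, some $\chi^\circ_k$ enters exactly one of $F_I$ and $F_{I'}$. It does so linearly, it has mean zero, and it is independent of the other factors. Hence $\E\ip{F_I}{F_{I'}}=0$, and
\begin{equation}\label{m2}
\E\|F\|_2^2=\sum_I\E\|F_I\|_2^2\le\sum_I|||\M_I|||^2\Big(\frac{12}B\Big)^{|I|}
\le9m^2\Big(\Big(1+\frac{12}B\Big)^2+\frac{48}B\Big)^m\le Cm^2.
\end{equation}

By \eqref{m1}, \eqref{m2} and the Paley--Zygmund inequality, $|F|>cm$ with probability at least $c$ in the labels and $\omega$ jointly. So some choice of labels gives \eqref{final}. This proves Main Theorem \ref{MT2}.\qed

\section{Proof of Main Theorem 1}\label{s:MT1}

Let $(\varphi_n)$ and $\Psi$ be as in Main Theorem \ref{MT1}, and write $\mathcal N(f)=\int|f|\Psi(|f|)\,d\PP$. Note that $\mathcal N(\epsilon f)\le\epsilon\mathcal N(f)$ for $0<\epsilon\le1$.

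\begin{lem}\label{glue}
If $\sum_{k\ge1}\mathcal N(2^kg_k)<\infty$, then there is $f\in L\Psi(L)$ with $S^*f=\infty$ almost everywhere on the set $\{\sup_kS^*g_k=\infty\}$.
\end{lem}

\begin{proof}
Take independent $t_k$ uniform on $[0,1]$, and let $f=\sum t_kg_k$. The series converges in $L^1$. We have $|f|\le\sup_k2^k|g_k|$, and the supremum is attained almost everywhere because $2^kg_k\to0$ almost everywhere. Hence $\mathcal N(f)\le\sum\mathcal N(2^kg_k)<\infty$.

Suppose that $|S_Jg_k|>u$ at a given point. Conditioning on all the $t_i$ with $i\ne k$, we see that $S^*f\le A$ at this point with probability at most $2A/u$. So at each point of the stated set, $S^*f=\infty$ almost surely. Fubini's theorem finishes the proof.
\end{proof}

Let $q$ be a weak limit in $L^2$ of a subsequence of $N^{-1}\sum_{n\le N}|\varphi_n|^2$. Then $0\le q\le M^2$ and $\int q=1$. So the set $Y_0=\{q>0\}$ has measure at least $M^{-2}$.

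Let $E\subset Y_0$ have positive measure. On $E$, with the normalized measure, the functions $M^{-1}\PP(E)^{1/2}\varphi_n$ form a bounded Bessel sequence. It satisfies \eqref{mass} because $\int_Eq>0$. Apply Main Theorem \ref{MT2} and extend the functions by zero. We obtain a constant $C=C(E)\ge1$ and, for all large $m$, functions $f_m$ with
$$\|f_m\|_1\le C,\qquad\|f_m\|_\infty\le\exp(Cm^2),\qquad\PP\big(E\cap\{S^*f_m>m/C\}\big)\ge1/C.$$
By \eqref{psi} and the monotonicity of $\Psi$, there are large integers $m_k$ such that
$$m_k\ge k4^k\Psi_k,\qquad\text{where }\Psi_k=\Psi(\exp(Cm_k^2)).$$
Put $g_k=f_{m_k}/(4^k\Psi_k)$. Then $\mathcal N(2^kg_k)\le C2^{-k}$, and $S^*g_k>k/C$ on a subset of $E$ of measure at least $1/C$. The upper limit of these subsets also has measure at least $1/C$. By Lemma \ref{glue}, some function in $L\Psi(L)$ has unbounded partial sums on a subset of $E$ of positive measure.

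Since $E$ was arbitrary, an exhaustion argument gives countably many functions $h_k\in L\Psi(L)$ such that the sets $\{S^*h_k=\infty\}$ cover almost all of $Y_0$. Apply Lemma \ref{glue} once more, to $g_k=\epsilon_kh_k$ with $\epsilon_k>0$ small enough. The resulting $f\in L\Psi(L)$ has $S^*f=\infty$ almost everywhere on $Y_0$.\qed

\section{Final remarks}\label{s:final}

\noindent 1) The function in Main Theorem \ref{MT1} can be taken real. At a point where $S^*f=\infty$, at most one $t\in[0,1]$ makes the partial sums of $\frac12(\operatorname{Re}f+t\operatorname{Im}f)$ bounded. By Fubini's theorem, almost every $t$ will do.

\medskip
\noindent 2) Completeness is not assumed in Bochkarev's theorem or in ours, and the Rademacher system in \eqref{rad} is not complete. We do not know whether some complete uniformly bounded system has almost everywhere convergent expansions on all of $L\sqrt{\log L}$. In particular, our results do not determine the threshold for the trigonometric system in its usual order.

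\medskip
\noindent 3) The proof uses recurrence and compactness, and gives no bound on the indices at which the partial sums become large. For the trigonometric system, \cite{Kon} and \cite{Ga} provide such bounds, as well as divergence at every point.

\end{document}
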